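\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{\mathbf d}
\newcommand{\vv}{\mathbf v}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}

\begin{document}

\title[CMC hypersurfaces]{The Topology of Embedded and Alexandrov Embedded Constant Mean Curvature Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
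We construct complete constant mean curvature (CMC) hypersurfaces in $\R^{n+1}$ by attaching many Delaunay ends to a closed hypersurface whose own mean curvature is not constant. As a consequence we determine, for every $n$, the closed manifolds which underlie Alexandrov embedded CMC hypersurfaces with Delaunay ends: they are exactly the boundaries of compact parallelizable manifolds. We also build properly embedded examples around an arbitrary closed manifold in high codimension. In particular, in all large dimensions every finitely presented group is the fundamental group of a properly embedded CMC hypersurface of finite topology.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface is stationary for area under volume preserving deformations exactly when its mean curvature $H$ is constant. In this paper a \emph{CMC hypersurface} is a connected, properly immersed hypersurface of $\R^{n+1}$, $n\ge2$, with $H\equiv1$. Alexandrov \cite{Alex} showed that the only closed embedded one is the round sphere. The rotationally invariant surfaces in $\R^3$ go back to Delaunay, and they have analogues in every dimension \cite{Hsiang}. The embedded periodic ones are called unduloids.

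For $n=2$ the embedded and Alexandrov embedded surfaces of finite topology have been studied extensively. By work of Meeks \cite{Meeks} and of Korevaar, Kusner, and Solomon \cite{KKS}, each end is asymptotic to an unduloid or a cylinder, and a surface with at most two ends is rotationally invariant. Korevaar and Kusner \cite{KK} showed that the whole surface stays near a piecewise linear graph. In the other direction, Kapouleas \cite{Kap} converted balanced graphs into CMC surfaces by placing spheres at the vertices and Delaunay pieces along the edges and rays. Breiner and Kapouleas \cite{BK} sharpened this construction and obtained a large class of embedded examples. Mazzeo and Pacard \cite{MP} attached Delaunay ends to minimal surfaces, and Mazzeo, Pacard, and Pollack \cite{MPP} attached one further end to a nondegenerate CMC surface. Kleene \cite{Kleene} constructed embedded examples of any genus with any number $\ge4$ of ends.

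For $n\ge3$ the question of which manifolds occur has much more content, and much less is known. Breiner and Kapouleas \cite{BK2} extended their construction to all dimensions; see also \cite{Jleli}. A hypersurface built around a graph is a connected sum of a sphere with copies of $\Ss^1\times\Ss^{n-1}$, with finitely many points removed, and its fundamental group is free. To the best of our knowledge this describes all previously known embedded or Alexandrov embedded examples with Delaunay ends.

In this paper we show that graphs account for only a small part of the picture. We call the closed manifold obtained by filling in the ends the \emph{underlying manifold} (Definition \ref{D:ends}), and we prove the following.
\begin{enumerate}
\item[(A)] Every closed immersed hypersurface with $H>1$ is a limit of CMC hypersurfaces with Delaunay ends, and Alexandrov embeddedness is preserved (Theorem \ref{T:approx}).
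\item[(B)] A closed connected $n$-manifold underlies an Alexandrov embedded CMC hypersurface with Delaunay ends if and only if it bounds a compact parallelizable manifold (Theorem \ref{T:class}). For example, every closed orientable three-manifold occurs in $\R^4$, and every exotic seven-sphere occurs in $\R^8$.
\item[(C)] If $K$ is any closed connected $k$-manifold and $n\ge n_0(k)$, then the boundary of a tube around $K$ in $\R^{n+1}$ underlies a \emph{properly embedded} CMC hypersurface with Delaunay ends (Theorem \ref{T:emb}). Hence in all large dimensions every finitely presented group occurs as a fundamental group.
\item[(D)] For every $n\ge3$, the manifold $T^2\times\Ss^{n-2}$ underlies a properly embedded CMC hypersurface with Delaunay ends (Theorem \ref{T:torus}). In particular the three-torus occurs in $\R^4$.
\end{enumerate}
Statement (C) replaces the graph of \cite{BK,BK2} by a manifold of any dimension, and it requires no balancing, length, or nondegeneracy condition on that manifold. Our examples have a large number of ends, and we do not estimate $n_0(k)$. We also do not obtain a complete list of the embedded types in a fixed dimension.

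The next subsections describe the construction.

\subsection*{The core and the parameters}
We start from a closed hypersurface, the \emph{core}, and a finite subset $P$. An unduloid with a small neck, attached at a point of $P$, acts on the core like a point force pulling outward. We choose $P$ and the sizes of the necks so that these forces, in an averaged sense, make up for the excess $H-1$. Each force has size about $h^n$, where $h$ is small. For (A) and (B) the core is fixed and the spacing of $P$ is comparable to $h$. For (C) and (D) the core is a tube around a dilated submanifold, its excess has size $h^n$, and the spacing is fixed. The idea of balancing a hypersurface against many small necks, modeled by Green's functions, comes from the doubling constructions of Kapouleas \cite{KapLD}.

\subsection*{Building blocks}
The only building block is half of an unduloid, perturbed to have prescribed boundary data in the high harmonics. Our analysis of it follows the approach of \cite{MP,MPP,Jleli}. We cut the unduloid at radius $h$, where the contribution of the neck to the second fundamental form has size one. At this radius we need no rates of convergence.

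\subsection*{The linearized equation}
The Jacobi operator of the core may have a kernel. On a tube it has a large number of small eigenvalues; this is the resonance which Mahmoudi, Mazzeo, and Pacard \cite{MMP} met in constructing CMC tubes around nondegenerate minimal submanifolds. We make no attempt to invert this operator. Instead we treat the sizes of the necks as unknowns, so that they play the role of the substitute kernel in \cite{BK}. Lemma \ref{L:sampling} shows that the equation can then be solved with uniform estimates, and that the sizes come out positive.

\subsection*{Embeddedness}
In (C) the number of ends tends to infinity with the dilation, and the ends must avoid each other along their entire length. We choose their directions by a counting argument on a sphere of high dimension. We then move the points of $P$ so that the relevant components of these directions are attained exactly.

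\subsection*{Outline of the Paper}
Section \ref{S:cores} defines families of cores and gives three examples. Section \ref{S:blocks} constructs the building blocks. In Section \ref{S:linear} we solve the linearized equation on the examples. In Section \ref{S:glue} we attach the ends by a fixed point argument, and in Section \ref{S:main} we prove the main theorems.

\subsection*{Notation and Conventions}
The mean curvature $H$ is the average of the principal curvatures, with sign such that the unit sphere with its outward normal has $H=1$. If $X$ is an immersion with unit normal $\nu$, we write $X_u:=X+u\nu$. Then
\begin{equation}\label{E:expand}
nH[X_u]=nH[X]-\LL u+Q(u),\qquad \LL:=\Delta+|A|^2 .
\end{equation}
Here $Q(u)$ is a sum of products of three factors: a component of $(u,\nabla u)$, a component of $(u,\nabla u,\nabla^2u)$, and a smooth function of the point and of $(u,\nabla u)$. For $u$ small in $C^1$, the last factor is controlled by $A$ and its derivatives.

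We fix $\alpha=1/2$. For positive functions $\dd$ and $\omega$ on a Riemannian manifold $(M,g)$ we set
\[
\|u:C^{j,\alpha}(M,\dd,g,\omega)\|:=\sup_{x\in M}\ \omega(x)^{-1}\|u:C^{j,\alpha}(B_{\dd(x)/10}(x),\dd(x)^{-2}g)\|.
\]
For a function $\varphi$ on $\Ss^{n-1}$, $\varphi^\low$ is its $L^2$ projection to the restrictions of affine functions, and $\varphi^\high:=\varphi-\varphi^\low$. We use the same notation on cylinders, slice by slice. Constants $C$ do not depend on $h$. The symbol $o(1)$ denotes a quantity which tends to zero with $h$, uniformly in the other variables of the construction.

\section{Families of Cores}\label{S:cores}

\begin{definition}\label{D:ends}
A CMC hypersurface $\Sigma$ \emph{has Delaunay ends} if, outside a compact set, it consists of finitely many normal graphs over halves of unduloids, given by functions which decay exponentially in $C^2$. Its \emph{underlying manifold} is obtained by cutting each end along a distant meridian sphere and gluing in a disk by means of the angular coordinate. We call $\Sigma$ \emph{Alexandrov embedded} if its immersion extends, on the side of the mean curvature vector, to a proper immersion of an $(n+1)$-manifold with boundary $\Sigma$, which outside a compact set consists of the solid tubes bounded by the ends.
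\end{definition}

Thus $\Sigma$ is diffeomorphic to its underlying manifold with finitely many points removed.

\begin{definition}\label{D:cores}
A \emph{family of cores} assigns the following to each $h$ in a sequence tending to zero: a closed connected Riemannian $n$-manifold $(M,g)$, a finite set $P\subset M$, a number $s\in[10h,1]$, a function $f$ on $M$, and immersions $X^\zeta:M\to\R^{n+1}$ with unit normals $\nu^\zeta$, depending smoothly on $\zeta$ in a compact convex subset $Z$ of a Euclidean space. We set
\[
\dd:=\min\{s,\max\{h,\dist(P,\cdot)\}\},\qquad \omega:=(h/s)^n+(h/\dd)^{n+1},
\]
\[
\|E\|_0:=\|E:C^{0,\alpha}(M,\dd,g,\omega)\|,\qquad \|u\|_2:=\|u:C^{2,\alpha}(M,\dd,g,h^n\dd^{2-n})\|,
\]
and we require the following.
\begin{enumerate}
\item The second fundamental forms of the $X^\zeta$ and their derivatives are bounded independently of $h$ and $\zeta$. The induced metrics differ from $g$ by $o(1)$ in each $C^j$, and $s$ is less than the injectivity radius of $g$.
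\item The points of $P$ are at mutual distance at least $s$. Either $s=10h$, or else $s$ is independent of $h$ and $n\ge3$.
\item $\|f\|_0\le C$ and $\|n(H[X^\zeta]-1)-f\|_0=o(1)$.
\end{enumerate}
\end{definition}

Fix a smooth radial function $\beta\ge0$ on $\R^n$, supported in $B_{1/4}$, with $\int\beta=|\Ss^{n-1}|$. For $p\in P$ let $\beta_p:=\beta(\dist(p,\cdot)/h)$. Let $\LL^\zeta$ denote the Jacobi operator of $X^\zeta$. The next two conditions take the place of the conditions of the same names for graphs in \cite{BK}.

\begin{definition}\label{D:flex}
A family of cores is \emph{flexible} if for each small $h$ there is a linear map $\mathcal R:E\mapsto(u,(\hat\tau_p)_{p\in P})$, continuous from $L^1(M)$ to $L^1(M)\times\R^P$, such that for all $E\in C^{0,\alpha}(M)$ and $\zeta\in Z$,
\[
\|u\|_2+\max_p|\hat\tau_p|\le C\|E\|_0,\qquad
\Big\|\LL^\zeta u+\sum_p\hat\tau_p\beta_p-E\Big\|_0\le o(1)\|E\|_0 .
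\]
It is moreover \emph{balanced} if the coefficients of $\mathcal Rf$ satisfy $\hat\tau_p\ge1/C$ for all $p$.

Suppose that $Z$ is a point and that a finite group $G$ of Euclidean isometries acts on $M$, preserving all the data. In this \emph{symmetric case} we ask only that $\mathcal R$ be defined on $G$-invariant functions, with $G$-invariant values.
\end{definition}

\subsection*{Examples of cores}
An \emph{$s$-net} is a set whose points are at mutual distance at least $s$, and which comes within distance $s$ of every point.

\begin{example}[Mean convex cores]\label{X:convex}
Let $X:M\to\R^{n+1}$ be a closed connected immersed hypersurface with $H>1$. Let $g$ be the induced metric, $Z$ a point, and $f:=n(H-1)$. Choose points of $M$ successively, each as far as possible from the set of its predecessors. Let $P$ consist of the first $N$ points, let $s$ be the least distance between two of them, and let $h:=s/10$. Then $P$ is an $s$-net, and $h\to0$ as $N\to\infty$.
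\end{example}

\begin{example}[Tubes]\label{X:tube}
Let $K$ be a closed connected manifold of dimension $k\ge1$, embedded in $\R^{2k+1}$. Let $n\ge10k$, $m:=n-k$, and $q:=n-2k$, so that $\R^{n+1}=\R^{2k+1}\times\R^q$. For large $L$ let $K_L:=LK$ and $h:=L^{-1/n}$. Define $\rho$ by $m/\rho=n+\Theta/L$, where the constant $\Theta>0$ is fixed in Proposition \ref{P:flex}. Then $0.89<\rho<1$.

Let $M$ be the unit normal bundle of $K_L$ in $\R^{n+1}$, and let
\[
X(x,\theta):=x+\rho\theta,\qquad \nu=\theta .
\]
Let $g$ be the metric defined by the normal connection, for which the fibers are round of radius $\rho$ and $M\to K_L$ is a Riemannian submersion. If $A_\theta=O(1/L)$ is the shape operator of $K_L$, then $dX=(1-\rho A_\theta)dx+\rho\nabla^\perp\theta$. It follows that the induced metric is $g+O(1/L)$, that $|A|^2=m/\rho^2+O(L^{-2})$, and that
\begin{equation}\label{E:tubeH}
n(H[X]-1)=f+O(L^{-2}),\qquad f:=h^n\big(\Theta-\langle\mathbf H,\theta\rangle\big).
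\end{equation}
Here $\mathbf H$ is the trace of the second fundamental form of $K$, evaluated at $x/L$. These estimates hold with all derivatives.

\emph{The points.} Let $\delta=\delta(k)$ be the constant of Lemma \ref{L:sampling} for a line bundle and $\eta=1/2$. Let $s:=\delta/\sqrt{2n}$, and let $\{x_j\}$ be an $s$-net in $K_L$. Take orthonormal bases $\{\mathbf e_a\}$ of $\R^q$ and $\{\mathbf e'_a\}$ of $\R^{k+1}$. Put $w_a:=\mathbf e'_a$ and $w_{a+k+1}:=-\mathbf e'_a$ for $1\le a\le k+1$, and $w_a:=0$ for $2k+2<a\le q$. The $2q$ unit vectors
\begin{equation}\label{E:cluster}
\frac{\pm\mathbf e_a+w_a/10}{|\pm\mathbf e_a+w_a/10|},\qquad 1\le a\le q,
\end{equation}
span $\R^q\oplus\R^{k+1}$ and add up to zero. We map them into the normal space at $x_j$, using an element $R_j\in O(q)$ on $\R^q$ and any isometry from $\R^{k+1}$ onto the normal space of $K_L$ in $\R^{2k+1}$. This gives a set $P_j$ of points $p=(x_j,\theta_p)$ of $M$, and we let $P:=\bigcup_jP_j$. We write $e_p\in\Ss^{q-1}$ for the direction of the $\R^q$ component of $\theta_p$. The $R_j$ are chosen in Lemma \ref{L:directions}.

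\emph{The parameters.} For $p\in P_j$ let $\Pi_p$ be the orthogonal projection of $\R^{n+1}$ onto the space of vectors normal both to $K_L$ at $x_j$ and to $\theta_p$. Let $Z$ be the product, over $p\in P$, of the balls of radius $\epsilon_h:=h\log(1/h)$ in the images of the $\Pi_p$. Using cutoff functions we choose diffeomorphisms $\Phi^\zeta$ of $M$, smooth in $\zeta$, supported in the balls $B_{s/2}(p)$, and within $O(\epsilon_h)$ of the identity in each $C^j$, such that
\[
\Phi^\zeta(p)=\big(x_j,(\theta_p+\zeta_p)/|\theta_p+\zeta_p|\big).
\]
We set $X^\zeta:=X\circ\Phi^\zeta$. The conditions of Definition \ref{D:cores} follow from \eqref{E:tubeH}.
\end{example}

\begin{lemma}\label{L:directions}
There is $n_0(k)\ge10k$ such that, for $n\ge n_0(k)$ and $L$ large, the $R_j$ can be chosen with the following property. If $p\in P_i$ and $p'\in P_j$ are distinct and $D:=|x_i-x_j|$, then
\[
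|e_p-e_{p'}|\ge1.3\quad\text{if }D\le6,\qquad |e_p-e_{p'}|\ge2/D\quad\text{if }D>6 .
\]
\end{lemma}

\begin{proof}
If $i=j$ then $|e_p-e_{p'}|\ge\sqrt2$. We choose the $R_i$ one at a time. Suppose that some have been chosen, and draw the next one, $R_i$, from Haar measure. Each $e_p$ with $p\in P_i$ is then uniformly distributed on $\Ss^{q-1}$. A spherical cap of angular radius $\vartheta\le\pi/2$ has measure at most $\sin^{q-1}\vartheta$. Thus $\{e:|e-e'|<\epsilon\}$ has measure at most $0.99^{q-1}$ if $\epsilon=1.3$, and at most $\epsilon^{q-1}$ if $\epsilon\le1$.

For $L$ large, a Euclidean ball of radius $D\in[6,2L^{1/2}]$ about $x_i$ contains at most $(C_kD\sqrt n)^k$ of the $x_j$, where $C_k$ depends only on $k$. In all there are $O(L^k)$ points $x_j$. Summing over dyadic ranges of $D$, the probability that some required inequality fails is at most
\[
4q^2(12C_k\sqrt n)^k\Big(0.99^{q-1}+\sum_{l\ge0}2^{lk}(3\cdot2^l)^{1-q}\Big)+O\big(L^{k-(q-1)/2}\big).
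\]
Since $q=n-2k$, the first term is less than $1/2$ for $n\ge n_0(k)$. The second tends to zero as $L\to\infty$.
\end{proof}

\begin{example}[Symmetric tubes around tori]\label{X:torus}
Let $n\ge3$, $m:=n-2$, and $\rho:=m/n$. Fix $\ell\ge3$ such that $m/\rho^2$ is not an eigenvalue of $-\Delta$ on $\R^2/\ell\mathbb Z^2$. For large $N\in\mathbb N$ let $L:=N\ell/2\pi$ and $h:=L^{-1/n}$. Let $K_L\subset\R^2\times\R^2\times\R^{n-3}$ be the product of the circles of radius $L$ about the origin in the first two factors. We define $M$, $X$, and $g$ as in Example \ref{X:tube}, and we let $Z$ be a point.

The outward normals $\nu_1,\nu_2$ of the circles and the standard basis of $\R^{n-3}$ form a parallel normal frame. Hence $(M,g)$ is the product of $K_L$ with a round $\Ss^m$ of radius $\rho$. Put $\theta_*:=(\nu_1+\nu_2)/\sqrt2$ and $\phi:=\langle\theta,\theta_*\rangle$. Then \eqref{E:tubeH} holds with $f=\sqrt2\,h^n\phi$.

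Let $G$ be generated by the symmetries of a regular $N$-gon in each $\R^2$, the exchange of these two planes, and the map $-1$ on $\R^{n-3}$. Let $P$ be the orbit, consisting of $N^2$ points, of $(x,\theta_*)$, where both components of $x$ are vertices of the polygon. Let $s$ be a small fixed number. The stabilizer of $p\in P$ fixes only the line through the origin and $X(p)$.
\end{example}

\section{The Building Blocks}\label{S:blocks}

\subsection*{Delaunay hypersurfaces}
We write points of $\R^{n+1}$ as $(x,z)\in\R^n\times\R$. Consider positive functions $r,\varrho$ and functions $\sigma,z$ of $t\in\R$ which solve
\begin{equation}\label{E:ode}
\begin{gathered}
r'=r\sigma,\qquad \varrho'=-(n-1)\varrho\sigma,\qquad \sigma'=-c\,(r-(n-1)\varrho),\qquad z'=rc,\\
\text{where}\quad c:=r+\varrho\quad\text{and}\quad\sigma^2+c^2=1 .
\end{gathered}
\end{equation}
The last relation is preserved by the equations, and $\tau:=r^{n-1}\varrho$ is constant. The map $Y(t,\theta):=(r\theta,z)$, $\theta\in\Ss^{n-1}$, has metric $r^2(dt^2+g_{\Ss^{n-1}})$ and outward normal $\nu=(c\theta,-\sigma)$. Its principal curvatures are $1+\varrho/r$, with multiplicity $n-1$, and $1-(n-1)\varrho/r$. It therefore has $H\equiv1$, and for small $\tau$ it is the unduloid of parameter $\tau$.

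Put $\gamma:=(n-2)/2$. A direct computation gives
\[
r^{2+\gamma}\LL(r^{-\gamma}w)=\LL_\tau w:=w''+\Delta_{\Ss^{n-1}}w-\kappa w,\qquad
\kappa:=\gamma^2\sigma^2+\gamma\sigma'-nr^2-n(n-1)\varrho^2 .
\]
Note that $\kappa-\gamma^2=O(c^2)$. The horizontal components of $\nu$ are Jacobi fields, so $r^\gamma c$ is a positive solution of $w''=(\kappa+n-1)w$. Consequently
\begin{equation}\label{E:positive}
\int_\R w'^2+(\kappa+n-1)w^2\ \ge0\qquad\text{for all }w\in H^1(\R).
\end{equation}

Let $\mu:=\gamma+3/2$ and $\mathcal C:=[0,\infty)\times\Ss^{n-1}$, and write $\|w\|_{j,\mu}:=\|w:C^{j,\alpha}(\mathcal C,1,dt^2+g_{\Ss^{n-1}},e^{-\mu t})\|$.

\begin{lemma}\label{L:dellinear}
There are $\tau_0>0$ and $C$, depending only on $n$, such that the following holds for any solution of \eqref{E:ode} with $\tau<\tau_0$. Given $E$ with $\|E\|_{0,\mu}<\infty$ and $\varphi=\varphi^\high\in C^{2,\alpha}(\Ss^{n-1})$, there is a unique $w$ with $\|w\|_{2,\mu}<\infty$, $\LL_\tau w=E$, and $w^\high(0,\cdot)=\varphi$. It satisfies $\|w\|_{2,\mu}\le C(\|E\|_{0,\mu}+\|\varphi\|_{C^{2,\alpha}})$.
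\end{lemma}

\begin{proof}
By subtracting an extension of $\varphi$ we may assume $\varphi=0$. Let $1\le T\le\infty$. Consider functions $w$ on $[0,T]\times\Ss^{n-1}$ such that $e^{\mu t}w$ is bounded, $w^\high$ vanishes on the boundary, and, if $T<\infty$, $w^\low$ has zero Cauchy data at $T$. We claim that
\begin{equation}\label{E:apriori}
\sup e^{\mu t}|w|\le C\sup e^{\mu t}|\LL_\tau w| .
\end{equation}

If not, there are $\tau_j\to0$, $T_j$, and $w_j$ with $\sup e^{\mu t}|w_j|=1$ and $\sup e^{\mu t}|\LL_{\tau_j}w_j|\to0$. Choose $t_j$ such that $e^{\mu t_j}\sup|w_j(t_j,\cdot)|\ge1/2$. We translate $t_j$ to $0$ and multiply $w_j$ by $e^{\mu t_j}$. Elliptic estimates for the high part and ODE estimates for the low part give a subsequence converging in $C^1_{\mathrm{loc}}$ up to the boundary. The limit is a nonzero solution $w$ of the limit equation on $I\times\Ss^{n-1}$, for an interval $I$. It satisfies $|w|\le e^{-\mu t}$ and the boundary conditions above at any finite endpoint of $I$.

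The limit of $(r,\varrho,\sigma)$ solves \eqref{E:ode} with $r\equiv0$ or $\varrho\equiv0$. Hence, up to translation, $c$ is $0$, $\sech t$, or $\sech((n-1)t)$. In each case $\kappa\to\gamma^2$ exponentially as $|t|\to\infty$, and \eqref{E:positive} holds.

Let $v(t)$ be the coefficient in $w$ of a spherical harmonic of degree $l$. Then $v''=(\kappa+l(l+n-2))v$. At each infinite end of $I$ this equation has a basis of solutions asymptotic to $e^{\pm(\gamma+l)t}$, or to $1$ and $t$ if $\gamma+l=0$. If $l\le1$, then $v$ either has zero Cauchy data at a point or decays at $+\infty$ at the rate $\mu>\gamma+l$. So $v=0$. If $l\ge2$, then $\mu<\gamma+l$, so $v$ decays exponentially at each infinite end of $I$. It also vanishes at each finite end. Integrating by parts and using \eqref{E:positive}, we get
\[
0=\int_I v'^2+\big(\kappa+l(l+n-2)\big)v^2\ \ge\ (n+1)\int_Iv^2 .
\]
Thus $w=0$, a contradiction which proves \eqref{E:apriori}.

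For $T<\infty$ we can solve $\LL_\tau w=E$ in the class above: the high part by the coercivity which follows from \eqref{E:positive}, and the low part as an initial value problem. Letting $T\to\infty$ gives existence. The estimate follows from \eqref{E:apriori} and Schauder theory, and uniqueness follows from \eqref{E:apriori} with $T=\infty$.
\end{proof}

\subsection*{Delaunay building blocks}
Given $\hat\tau>0$ and small $h$, we let $Y$ be determined by
\[
r(0)=h,\qquad\varrho(0)=\hat\tau h,\qquad\sigma(0)<0,\qquad z(0)=0 .
\]
Then $\tau=\hat\tau h^n$. For $\varphi$ on $\Ss^{n-1}$ let $\mathcal H\varphi$ be its harmonic extension to the unit ball. For $0<|y|\le1$ put
\[
\Gamma(y):=\int_{|y|}^1\lambda^{1-n}\,d\lambda,\qquad V_0:=\tfrac12(1-|y|^2)+\hat\tau\,\Gamma+\mathcal H\varphi .
\]

\begin{prop}\label{P:block}
Fix $\Lambda\ge1$. For $h$ small, $\hat\tau\in[1/\Lambda,\Lambda]$, and $\varphi=\varphi^\high$ with $\|\varphi\|_{C^{2,\alpha}}\le\Lambda$, there is a function $u$ on $\mathcal C$ such that $Y_u$ is an embedding with $H\equiv1$. Its image $\EE=\EE[\hat\tau,\varphi]$ has the following properties.
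\begin{enumerate}
\item $\|u:C^{2,\alpha}(\mathcal C,1,dt^2+g_{\Ss^{n-1}},re^{-t/2})\|\le Ch$. Moreover $u(0,\cdot)=h^2\hat\varphi$, where $\hat\varphi^\high=\varphi$ and $\hat\varphi^\low=o(1)$.
\item $\partial\EE$ projects to the boundary of $hD$, where $D\subset\R^n$ is an open star-shaped $o(1)$-perturbation of the unit ball. For any fixed $\eta\in(0,1/2)$ and $h$ small, a neighborhood of $\partial\EE$ in $\EE$ is the graph $z=h^2V(x/h)$ of a function $V$ on $\overline D\setminus B_\eta$. This function is bounded in $C^{2,\alpha}$, and $V-V_0=o(1)$ in $C^3(\{\eta\le|y|\le3/4\})$.
\item For any fixed $\Lambda'>0$ and $h$ small,
\[
\EE\setminus\partial\EE\ \subset\ \big(hD\times(-Ch^2,\infty)\big)\cup\{z\ge|x|^2/4+\Lambda'h^2\}.
\]
\item $\EE$ lies within distance $1+Ch$ of the ray $\{(0,\lambda):\lambda\ge1\}$.
\item $u$ depends continuously, in $C^2_{\mathrm{loc}}$, on $\hat\tau$ and on $\varphi$ in the uniform topology. The construction commutes with the action of $O(n)$.
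\end{enumerate}
\end{prop}

\begin{proof}
\emph{Existence.} Write $u=h^2(h/r)^\gamma w$. Since $|r'/r|\le1$ we have $h/r\le e^t$, and therefore
\begin{equation}\label{E:weight}
r^{-1}\,h^2(h/r)^\gamma e^{-\mu t}=h\,(h/r)^{\gamma+1}e^{-\mu t}\le h\,e^{-t/2}.
\end{equation}
By \eqref{E:ode}, the piece $|t-t_0|\le1$ of $Y$ has uniformly bounded geometry after dilation by $1/r(t_0)$. On such a piece $r^2Q(u)$ therefore has size $|u|^2/r$, in the appropriate H\"older norms, and the corresponding Lipschitz estimate holds. By \eqref{E:expand} and \eqref{E:weight}, the equation $H[Y_u]=1$ takes the form $\LL_\tau w=\mathcal Q(w)$, where $\mathcal Q(0)=0$ and, on bounded sets,
\[
\|\mathcal Q(w)-\mathcal Q(\tilde w)\|_{0,\mu}\le Ch\,(\|w\|_{2,\mu}+\|\tilde w\|_{2,\mu})\|w-\tilde w\|_{2,\mu}.
\]
By Lemma \ref{L:dellinear} and the contraction principle there is a unique solution with $w^\high(0,\cdot)=\varphi$ and $\|w\|_{2,\mu}\le C\Lambda$. This gives the estimate in (1). Item (5) follows from the uniqueness and the Arzel\`a--Ascoli theorem.

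\emph{The limit near the boundary.} Take any sequence $h\to0$, and pass to a subsequence along which $\hat\tau$ converges, $\varphi$ converges in $C^2$, and $w$ converges in $C^2_{\mathrm{loc}}(\mathcal C)$. Put $y:=e^{-t}\theta$. On bounded intervals of $t$ we have
\[
r/h\to|y|,\qquad c/h\to|y|+\hat\tau|y|^{1-n},\qquad\sigma\to-1,\qquad z/h^2\to\tfrac12(1-|y|^2)+\hat\tau\,\Gamma .
\]
The limit of $u/h^2$ is harmonic on the punctured unit ball and is bounded by $C|y|^{3/2}$. It thus extends harmonically across $0$, where it vanishes together with its gradient. So it has no low part, and it equals $\mathcal H\varphi$. This completes (1).

We have $Y_u=(R\theta,\mathsf z)$, with $R:=r+uc>0$ and $\mathsf z:=z-u\sigma$. On bounded intervals, $R/h\to|y|$ and $\mathsf z/h^2\to V_0(y)$ in $C^2$, with bounds in $C^{2,\alpha}$. This gives (2); the $C^3$ convergence follows from interior estimates for the equation $-\operatorname{div}\big(\nabla V/\sqrt{1+h^2|\nabla V|^2}\big)=n$.

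\emph{Embeddedness.} It suffices to show that each curve $t\mapsto(R,\mathsf z)(t,\theta)$ is simple. Since $c=r+\tau r^{1-n}\ge\tau^{1/n}\ge h/C$, item (1) gives
\[
\partial_t\mathsf z\ge r\,(c-Che^{-t/2})>0\qquad\text{for }t\ge t_1,
\]
where $t_1$ is independent of $h$. Since $V_0\to\infty$ as $y\to0$, we can fix $t_2>t_1$ so that, for small $h$, $\mathsf z(t_2,\theta)$ exceeds all values of $\mathsf z$ on $\{t\le t_1\}$. For small $h$ we also have $\partial_tR<0$ on $[0,t_2]$. Thus the curve is injective on $[0,t_2]$ and on $[t_1,\infty)$, and its parts over $[0,t_1]$ and $[t_2,\infty)$ are at different heights. Hence it is simple.

\emph{Position.} The part $0<t\le t_2$ lies in $hD\times(-Ch^2,\infty)$, and we may take $t_2$ as large as we wish. By \eqref{E:ode}, $(z-r^2/2)'=r(c-r\sigma)\ge0$. Using $|u|\le Chr$ and $r(t_2)\le h$, we obtain for $t\ge t_2$
\[
\mathsf z\ \ge\ \tfrac12r^2+z(t_2)-\tfrac12h^2-Chr\ \ge\ \tfrac14R^2+z(t_2)-C'h^2 ,
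\]
with $C'$ independent of $t_2$. As $z(t_2)/h^2$ can be made arbitrarily large, this gives (3). Finally $c\ge r$ and $\sigma\le\sqrt{1-r^2}$, so $z+\sqrt{1-r^2}$ is nondecreasing. Hence $Y(\mathcal C)$ lies within distance $1$ of $\{(0,\lambda):\lambda\ge\sqrt{1-h^2}\}$, and (4) follows.
\end{proof}

\subsection*{Caps}
Let $\widetilde\Gamma$ solve $-\Delta\widetilde\Gamma=\beta$ on the unit ball, with zero boundary values. Then $\widetilde\Gamma=\Gamma$ for $|y|\ge1/4$. Fix a smooth radial function $\psi$ which is $0$ for $|y|\le1/4$ and $1$ for $|y|\ge1/2$.

\begin{definition}\label{D:cap}
The \emph{cap} of $\EE[\hat\tau,\varphi]$ is the graph $z=h^2\widetilde V(x/h)$ over $h\overline D$, where $\widetilde V:=V$ for $|y|\ge1/2$, and
\[
\widetilde V:=\tfrac12(1-|y|^2)+\hat\tau\,\widetilde\Gamma+\mathcal H\varphi+\psi\,(V-V_0)\qquad\text{for }|y|\le3/4 .
\]
We write its mean curvature as $nH=n+F(y)$.
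\end{definition}

The cap coincides with $\EE$ near their common boundary. The function $F=F[\hat\tau,\varphi]$ is supported in $\overline B_{1/2}$ and depends continuously on $(\hat\tau,\varphi)$. We have $nH=-\Delta\widetilde V+O(h^2)$ in $C^1(B_{3/4})$, so Proposition \ref{P:block}(2) gives
\begin{equation}\label{E:cap}
\|F-\hat\tau\beta\|_{C^1}=o(1).
\end{equation}

\section{The linearized equation}\label{S:linear}

\subsection*{Solving modulo point sources}
Let $K$ be a closed Riemannian $k$-manifold with metric $g$. Let $\mathcal V\to K$ be a Euclidean vector bundle with a metric connection, and let $\Delta$ be the connection Laplacian. We say that these are \emph{$\epsilon$-flat at scale $s$} if, in the metric $s^{-2}g$, the injectivity radius is at least $1/\epsilon$, and the curvatures of $K$ and $\mathcal V$ and their first two derivatives are bounded by $\epsilon$.

Let $\{x_j\}$ be an $s$-net with Voronoi cells $U_j$, so that $B_{s/2}(x_j)\subset U_j\subset\overline B_s(x_j)$. Over $B_{2s}(x_j)$ we identify the fibers with $\mathcal V_{x_j}$ by radial parallel transport. Let $b_j\ge0$ be functions supported in $B_{s/2}(x_j)$ with $\int b_j=1$. For an integrable section $E$ put
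\[
|E|_*:=\max_j\frac1{|U_j|}\int_{U_j}|E| .
\]

\begin{lemma}\label{L:sampling}
Given $\eta\in(0,1)$, there are $\delta,\epsilon\in(0,1)$, depending only on $\eta$, $k$, and the rank of $\mathcal V$, with the following property. Suppose that $K$ and $\mathcal V$ are $\epsilon$-flat at scale $s$, and that $\kappa$ is a function with $|\kappa|\le\delta^2/s^2$. Then there is a linear map $E\mapsto(u,(\xi_j))$, with $\xi_j\in\mathcal V_{x_j}$, such that
\[
(\Delta+\kappa)u+\sum_j\xi_jb_j=E,\qquad |u|_*\le\frac{s^2}{\delta^2}|E|_*,\qquad \Big|\xi_j-\int_{U_j}E\Big|\le\eta\,|U_j|\,|E|_* .
\]
\end{lemma}

\begin{proof}
We rescale so that $s=\delta$, and hence $|\kappa|\le1$. We take $\epsilon$ so small, in terms of $\delta$, that the rescaled geometry is bounded at unit scale and the volume element in polar coordinates is at most $Cd^{k-1}e^{d/4}$ at distance $d$. In this proof $C$ depends only on $k$ and the rank.

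Let $\mathcal G:=(\Delta-1)^{-1}$. Its kernel satisfies
\begin{equation}\label{E:green}
|\nabla_x\mathcal G(x,x')|\le C\,d^{1-k}e^{-d/2},\qquad d:=\dist(x,x').
\end{equation}
For $d\le1$ this is the usual local estimate. For $d\ge1$, testing the equation against a cutoff of $e^{d}\mathcal G$ bounds the $L^2$ norm of $e^{d/2}\mathcal G$ away from $x'$. Interior estimates then bound $\mathcal G$ and its gradient by $Ce^{-d/2}$, and the same argument with $1/2$ replaced by $2/3$ absorbs the power of $d$.

Define $\mathcal TF:=F-\sum_j\big(\int_{U_j}F\big)b_j$. We claim that
\begin{equation}\label{E:dipole}
|\mathcal G\mathcal TF|_*\le C\delta\,|F|_* .
\end{equation}
Let $\chi$ be a section supported in $U_i$ with $|\chi|\le1/|U_i|$, and put $v:=\mathcal G\chi$. By \eqref{E:green}, $|\nabla v|\le C(\delta+d)^{1-k}e^{-d/2}$, where now $d=\dist(x_i,\cdot)$. The restriction of $\mathcal TF$ to each $U_j$ has integral zero. Therefore
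\[
\Big|\int\langle\chi,\mathcal G\mathcal TF\rangle\Big|=\Big|\sum_j\int_{U_j}\langle v-v(x_j),\mathcal TF\rangle\Big|
\le2\delta\,|F|_*\sum_j|U_j|\sup_{\overline B_\delta(x_j)}|\nabla v| .
\]
The last sum is at most $C\int_0^\infty e^{-d/4}\,dd$. This proves \eqref{E:dipole}.

For small $\delta$ we can thus solve $F+(\kappa+1)\mathcal G\mathcal TF=E$ by a Neumann series, with $|F-E|_*\le\eta|E|_*$. Put $u:=\mathcal G\mathcal TF$ and $\xi_j:=\int_{U_j}F$. Then $|u|_*\le|E|_*$ for small $\delta$, and
\[
(\Delta+\kappa)u=\mathcal TF+(\kappa+1)u=E-\sum_j\xi_jb_j .\qedhere
\]
\end{proof}

The next lemma converts integral bounds into bounds for the norms of Definition \ref{D:cores}.

\begin{lemma}\label{L:upgrade}
For a family of cores, let $\LL_0=\Delta_g+\kappa$, with $\kappa$ bounded in $C^1$. If $\|\LL_0u\|_0\le1$, and $\int_{B_s(x)}|u|\le h^ns^2$ for all $x\in M$, then $\|u\|_2\le C$.
\end{lemma}

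\begin{proof}
If $s=10h$ this is the interior Schauder estimate at scale $h$. Otherwise $s$ is fixed and $n\ge3$, and the local representation formula gives
\[
|u(x)|\le Ch^n+C\int_{B_s(x)}\dist(x,\cdot)^{2-n}\,\omega .
\]
The ball $B_{\dd(x)/2}(x)$ contributes at most $C\dd(x)^2\omega(x)$ to the integral. The rest contributes at most $C\dd(x)^{2-n}\int_{B_s(x)}\omega\le Ch^n\dd(x)^{2-n}$. Since $\dd^2\omega\le2h^n\dd^{2-n}$, we obtain $|u|\le Ch^n\dd^{2-n}$. The Schauder estimate at scale $\dd$ finishes the proof.
\end{proof}

\subsection*{The linearized equation on the cores}

\begin{prop}\label{P:flex}
The families of Examples \ref{X:convex}, \ref{X:tube}, and \ref{X:torus} are flexible and balanced. In Example \ref{X:tube} we take $\Theta$ large in terms of $K$ and $n$, and Example \ref{X:torus} falls under the symmetric case.
\end{prop}

\begin{proof}
\emph{Mean convex cores.} We apply Lemma \ref{L:sampling} to functions on $M$, with the net $P$, $\kappa=|A|^2$, $b_p=\beta_p/\int\beta_p$, and $\eta=\min f/(2\max f)$. Its hypotheses hold for small $h$. Put $\hat\tau_p:=\xi_p/\int\beta_p$. Both $|U_p|$ and $\int\beta_p$ are comparable to $h^n$, so flexibility follows from Lemma \ref{L:upgrade}. For $E=f$ we have $\xi_p\ge\frac12|U_p|\min f$, so the family is balanced.

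\emph{Tubes.} Let $\LL_0:=\Delta_g+m/\rho^2$. We decompose a function on $M$ into spherical harmonics along the fibers:
\[
E=E^0(x)+\langle E^1(x),\theta\rangle+E^\perp .
\]
Here $E^1$ is a normal vector field on $K_L$, and $E^\perp$ contains the harmonics of degree at least two. The operator $\LL_0$ preserves this decomposition. It acts by $\Delta_{K_L}+m/\rho^2$ on the first part and by the normal connection Laplacian on the second. On the third, $-\LL_0\ge(m+2)/\rho^2>2$.

For $p\in P_j$ we trivialize $M$ near $x_j$ by radial parallel transport, and we put
\[
\beta_p^*(x,\theta):=\beta\Big(h^{-1}\sqrt{\dist_{K_L}(x,x_j)^2+\rho^2\dist_{\Ss^m}(\theta,\theta_p)^2}\Big).
\]
Then $\|\beta_p^*-\beta_p\|_0=o(1)$. By rotational symmetry about $\theta_p$,
\[
(\beta_p^*)^0=c_jb_j,\qquad(\beta_p^*)^1=c_j'b_j'\,\theta_p .
\]
Here $b_j,b_j'\ge0$ have integral one, $c_j,c_j'$ are comparable to $h^n$, and none of these depend on $p\in P_j$.

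Suppose $\|E\|_0\le1$. The integral of $|E|$ over the part of $M$ above any unit ball is at most $Ch^n$, so $|E^0|_*+|E^1|_*\le Ch^n$. For $L$ large we have $m/\rho^2\le2n=\delta^2/s^2$. We can therefore apply Lemma \ref{L:sampling}, with $\eta=1/2$, to $E^0$ and the $b_j$, obtaining $u^0$ and $\xi_j^0$. We also apply it to $E^1$ and the $b_j'$ on the normal bundle, obtaining $u^1$ and $\xi_j^1$. In this second application $\kappa=0$, so there is no condition on $s$ other than flatness, which holds for $L$ large.

Let $S_j:=\sum_{p\in P_j}\theta_p\otimes\theta_p$. By \eqref{E:cluster}, $S_j$ is invertible on the normal space, with a bound depending only on $k$ and $n$, and $\sum_{p\in P_j}\theta_p=0$. Define
\begin{equation}\label{E:weights}
\hat\tau_p:=\frac{\xi_j^0}{2q\,c_j}+\frac{\langle S_j^{-1}\xi_j^1,\theta_p\rangle}{c_j'},\qquad p\in P_j .
\end{equation}
Then $|\hat\tau_p|\le C$, $\sum_{P_j}\hat\tau_pc_j=\xi_j^0$, and $\sum_{P_j}\hat\tau_pc_j'\theta_p=\xi_j^1$. Put $F:=E-\sum_p\hat\tau_p\beta_p^*$, so that $\|F\|_0\le C$. Let $u^\perp$ be the unique function of the third type with $\LL_0u^\perp=F^\perp$. Then $u:=u^0+\langle u^1,\theta\rangle+u^\perp$ solves $\LL_0u=F$.

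We estimate $u^\perp$ by duality. Let $|\chi|\le1$ be supported above a unit ball of $K_L$, and let $d$ be the distance in $K_L$ from this ball. Let $v=v^\perp$ solve $\LL_0v=\chi^\perp$. Multiplication by $e^d$ preserves the third type of function, on which $-\LL_0>2$. Testing against $e^{2d}v$ thus gives $\int e^{2d}v^2\le C$, and interior estimates give $|v|\le Ce^{-d}$. Since balls in $K_L$ have volume at most $Ce^{d/4}$,
\[
\Big|\int\chi u^\perp\Big|=\Big|\int vF\Big|\le Ch^n .
\]
Together with the bounds for $u^0$ and $u^1$, this shows $\int_{B_s(x)}|u|\le Ch^n$ for all $x$. By Lemma \ref{L:upgrade}, $\|u\|_2\le C$.

The coefficients of $\LL^\zeta-\LL_0$ are $O(\epsilon_h)$, with their derivatives. Also
\[
\omega\ge(h^n)^{\frac1{n+1}}\big((h/\dd)^{n+1}\big)^{\frac n{n+1}}=h^{\frac n{n+1}}(h/\dd)^n .
\]
Hence $\|(\LL^\zeta-\LL_0)u\|_0\le C\epsilon_hh^{-n/(n+1)}=o(1)$, and the family is flexible.

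For $E=f$ we have $E^0=\Theta h^n$ and $E^1=-h^n\mathbf H$. Thus $\xi_j^0\ge\frac12\Theta h^n|U_j|$ and $|\xi_j^1|\le Ch^n$. By \eqref{E:weights}, $\hat\tau_p\ge\Theta/C-C$ for $L$ large, with $C$ independent of $\Theta$. We fix $\Theta$ so that this is positive.

\emph{Symmetric tubes.} Let $\LL_0$ be as above. Functions invariant under $G$ descend to the fixed closed manifold $(\R^2/\ell\mathbb Z^2)\times\Ss^m$, on which $P$ becomes one point $p$. By the choice of $\ell$, the kernel of $\LL_0$ there consists of the linear functions of $\theta$, and the invariant ones are the multiples of $\phi$. Given an invariant $E$, put $\hat\tau_p:=\int E\phi/\int\beta_p\phi$, and let $u$ be the solution of $\LL_0u=E-\hat\tau_p\beta_p$ orthogonal to the kernel. Since $\int\beta_p\phi=(|\Ss^{n-1}|+o(1))h^n$, we have $|\hat\tau_p|\le C\|E\|_0$. The Green's operator is bounded on $L^1$, so $\int|u|\le Ch^n\|E\|_0$. Flexibility follows as in the previous case. For $E=f=\sqrt2\,h^n\phi$, the coefficient $\hat\tau_p$ converges to a positive number.
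\end{proof}

\section{Attaching the Ends}\label{S:glue}

We look for a graph over the core which contains the cap of a building block near each point of $P$, and which has $H\equiv1$ elsewhere. The function $\mathcal Z$ below allows us to impose conditions on the axes of the ends. It plays no role when $Z$ is a point.

\begin{theorem}\label{T:glue}
Consider a flexible, balanced family of cores, and for each $h$ let $\mathcal Z:Z\times(\Ss^n)^P\to Z$ be continuous. For $h$ small there exist $\zeta\in Z$, a function $u$ with $\|u\|_2\le C$, and for each $p\in P$ Euclidean coordinates $(x,z)$ and a building block $\EE_p$ in these coordinates, such that the following hold.
\begin{enumerate}
\item The origin of the coordinates at $p$ is within $Ch^2$ of $X^\zeta(p)$. The direction $\vv_p$ of the $z$-axis is within $Ch$ of $\nu^\zeta(p)$. Moreover $\mathcal Z(\zeta,(\vv_p))=\zeta$.
\item The constant $\Lambda$ of Proposition \ref{P:block} for the $\EE_p$ is independent of $h$ and $p$.
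\item $X^\zeta_u$ maps a disk in $B_{2h}(p)$ onto the cap of $\EE_p$. Replacing each cap by $\EE_p$ yields a CMC hypersurface $\Sigma$ with $|P|$ Delaunay ends and underlying manifold $M$.
\end{enumerate}
In the symmetric case the construction is $G$-invariant.
\end{theorem}

\begin{proof}
\emph{The unknowns.} Let $\mathcal B$ be the set of triples $(\zeta,E,(\mathbf a_p)_{p\in P})$ such that $\zeta\in Z$, $\|E\|_0\le\epsilon$, and each $\mathbf a_p(y)=a_p+b_p\cdot y$ is an affine function on $\R^n$ with $|a_p|+|b_p|\le C_1$. The constants $\epsilon\le1$ and $C_1$ are chosen below. With the uniform topology on $E$, the set $\mathcal B$ is compact and convex.

Given an element of $\mathcal B$, put $(u,(\hat\tau_p)):=\mathcal R(f+E)$. Then $\|u\|_2\le C$. Since the family is balanced, we can fix $\epsilon$ so that $1/C\le\hat\tau_p\le C$. By the structure of $Q$ in \eqref{E:expand},
\[
|Q(u)|\le C\,h^n\dd^{1-n}\cdot h^n\dd^{-n}=Ch\,(h/\dd)^{2n-1}\le Ch\,\omega ,
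\]
and the same bound holds for the scaled H\"older seminorm. Definitions \ref{D:cores} and \ref{D:flex} therefore give
\begin{equation}\label{E:error}
\Big\|nH[X^\zeta_u]-n+E-\sum_p\hat\tau_p\beta_p\Big\|_0=o(1).
\end{equation}

\emph{The building block at $p$.} First take Euclidean coordinates centered at $X^\zeta(p)$, with vertical direction $\nu^\zeta(p)$, depending continuously on $\zeta$. Near $p$ the image of $X^\zeta_u$ is a graph $z=h^2U_p(x/h)$ with $\|U_p\|_{C^{2,\alpha}(B_3)}\le C$. This bound does not involve $C_1$. We fix $C_1$ so that the coefficients of $(U_p|_{\Ss^{n-1}})^\low$ always satisfy $|a|+|b|\le C_1-1$.

Now move the origin to $(0,h^2a_p)$, and apply the smallest rotation which turns the vertical direction into that of $(-hb_p,1)$. This defines the coordinates at $p$ and the vector $\vv_p$, and the two bounds in (1) hold. In the new coordinates the graph is $z=h^2\widehat U_p(x/h)$, where $\widehat U_p$ is bounded in $C^{2,\alpha}(B_2)$ and $\widehat U_p=U_p-\mathbf a_p+o(1)$ uniformly.

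Let $Y$ be the unduloid of Section \ref{S:blocks} with parameter $\hat\tau_p$, in the new coordinates. Define $\varphi_p$ on $\Ss^{n-1}$ by requiring that $Y(0,\theta)+h^2\varphi_p(\theta)\nu(0,\theta)$ lie on the graph. This means
\[
-\sigma(0)\,\varphi_p(\theta)=\widehat U_p\big((1+h\,c(0)\varphi_p(\theta))\,\theta\big),
\]
where $c(0)=O(h)$ and $\sigma(0)=-1+O(h^2)$. By the implicit function theorem $\varphi_p$ is well defined and bounded in $C^{2,\alpha}$, and
\begin{equation}\label{E:trace}
\varphi_p=(U_p-\mathbf a_p)|_{\Ss^{n-1}}+o(1).
\end{equation}
We can thus fix $\Lambda$ and put $\EE_p:=\EE[\hat\tau_p,\varphi_p^\high]$. Let $\hat\varphi_p$ be its boundary function from Proposition \ref{P:block}(1).

On $B_{2h}(p)$ let $y_p:=h^{-1}x\circ X^\zeta_u$ and $F_p:=F[\hat\tau_p,\varphi_p^\high]\circ y_p$, and extend $F_p$ by zero. In the metric $h^{-2}g$, the map $y_p$ is $o(1)$-close in $C^1$ to normal coordinates at $p$. Hence $F_p$ is supported in $B_h(p)$, and by \eqref{E:cap},
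\begin{equation}\label{E:Fp}
\Big\|\sum_p(F_p-\hat\tau_p\beta_p)\Big\|_0=o(1).
\end{equation}

\emph{The fixed point.} Define $\mathcal J(\zeta,E,(\mathbf a_p)):=(\zeta',E',(\mathbf a_p'))$ by
\[
\zeta':=\mathcal Z(\zeta,(\vv_p)),\qquad E':=E+nH[X^\zeta_u]-n-\sum_pF_p,\qquad \mathbf a_p':=\mathbf a_p+(\varphi_p-\hat\varphi_p)^\low .
\]
By \eqref{E:error} and \eqref{E:Fp}, $\|E'\|_0=o(1)$. By \eqref{E:trace} and Proposition \ref{P:block}(1), $\mathbf a_p'=(U_p|_{\Ss^{n-1}})^\low+o(1)$. So $\mathcal J$ maps $\mathcal B$ to itself for small $h$. The function $u$ is bounded in $C^{2,\alpha}$ and depends continuously on $E$ in $L^1$, hence also in $C^2$. With Proposition \ref{P:block}(5), this shows that $\mathcal J$ is continuous. Schauder's theorem provides a fixed point. In the symmetric case $\mathcal J$ preserves the compact convex set of $G$-invariant elements, and we take the fixed point there.

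At the fixed point,
\[
nH[X^\zeta_u]=n+\sum_pF_p\qquad\text{and}\qquad\varphi_p=\hat\varphi_p .
\]
The second equation says that the graph of $\widehat U_p$ contains $\partial\EE_p$. Thus $\widehat U_p$ and the cap function $\widetilde V$ of $\EE_p$ agree on $\partial D$. By the first equation, both solve
\[
-\operatorname{div}\frac{\nabla U}{\sqrt{1+h^2|\nabla U|^2}}=n+F[\hat\tau_p,\varphi_p^\high](y)\qquad\text{in }D .
\]
By the maximum principle they are equal. So $X^\zeta_u$ contains the cap of $\EE_p$, and it has $H\equiv1$ outside the caps. Each cap agrees with its block near their boundary. The replacement therefore gives a $C^{2,\alpha}$ hypersurface $\Sigma$ with $H\equiv1$, which is smooth by elliptic regularity. It has Delaunay ends by Proposition \ref{P:block}(1). Each block is parametrized by $\mathcal C$ with the same angular coordinate as the boundary of its cap, so the underlying manifold is $M$.
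\end{proof}

\section{The Main Theorems}\label{S:main}

\subsection*{Alexandrov embedded hypersurfaces}

\begin{theorem}\label{T:approx}
Let $X:M\to\R^{n+1}$, $n\ge2$, be a closed connected immersed hypersurface with $H>1$, and let $\epsilon>0$. For every sufficiently large $N$ there is a CMC hypersurface $\Sigma$ with exactly $N$ Delaunay ends and underlying manifold $M$. Outside $N$ disjoint disks of total volume less than $\epsilon$, its immersion is $\epsilon$-close to $X$ in $C^1$. If $X$ extends to an immersion of a compact manifold $W$ with boundary $M$ and outward normal $\nu$, then $\Sigma$ is Alexandrov embedded.
\end{theorem}

\begin{proof}
Apply Theorem \ref{T:glue} to Example \ref{X:convex}, using Proposition \ref{P:flex}. We have $|u|\le Ch^2$ and $|\nabla u|\le Ch$, so $X_u\to X$ in $C^1$. The disks $\{|y_p|\le\eta\}$ have total volume at most $C\eta^n$, which is less than $\epsilon$ for a suitable fixed $\eta$. Over the rest of each cap we parametrize $\Sigma$ by $(hy_p,h^2V(y_p))$. By Proposition \ref{P:block}(2), this differs from $X_u$ by $O(h)$ in $C^1$.

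Now suppose that $W$ is given. Using a collar, we extend $X_u$ to an immersion of $W$. In the coordinates at $p$, the region
\[
\Omega_p:=\{(x,z):x\in hD,\ -h<z\le h^2\widetilde V(x/h)\}
\]
is the injective image of a subset of $W$ adjacent to the cap, and these subsets are disjoint. By Proposition \ref{P:block}(3), $\EE_p$ meets the side and the bottom of $\Omega_p$ only along $\partial\EE_p$. Together with them it bounds a region $\Omega_p'$, which far out is the solid tube inside the end. Replacing each $\Omega_p$ by $\Omega'_p$ gives the required immersed manifold with boundary $\Sigma$.
\end{proof}

We now use the following theorem of Lawson and Michelsohn \cite{LM}: \emph{a compact domain in a Riemannian $(n+1)$-manifold which has a handle decomposition with all handles of index at most $n-1$ is isotopic to a domain whose boundary has positive mean curvature.}

\begin{theorem}\label{T:class}
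Let $M$ be a closed connected manifold of dimension $n\ge2$. The following are equivalent.
\begin{enumerate}
\item $M$ underlies an Alexandrov embedded CMC hypersurface in $\R^{n+1}$ with Delaunay ends.
\item For every sufficiently large $N$, $M$ underlies such a hypersurface with exactly $N$ ends.
\item $M$ is the boundary of a compact parallelizable manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (1). Assume (1). We cut off the solid tubes of the immersed $(n+1)$-manifold along distant flat disks, and smooth the corners. The result is a compact manifold with boundary $M$. It is parallelizable because it is immersed in $\R^{n+1}$. This proves (3).

Assume (3). We claim that $M$ bounds a compact connected parallelizable manifold $W$ with handles of index at most $n-1$. For $n=2$ we take a handlebody. For $n=3$, every closed orientable three-manifold bounds a four-ball with evenly framed $2$-handles attached \cite{Kaplan}, and this manifold is parallelizable. For $n\ge4$, surgery in the interior makes a connected parallelizable filling simply connected and keeps it parallelizable \cite[Lemma 3.4 and Theorem 5.5]{KM}. The pair $(W,M)$ is then $1$-connected and $\dim W\ge5$. By \cite[Theorem 3]{Wall}, $W$ is obtained from a collar of $M$ by attaching handles of index at least two. The dual decomposition proves the claim.

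Attach an open collar to $W$. The resulting open parallelizable manifold immerses in $\R^{n+1}$ \cite{Hirsch}, and we give it the induced flat metric. By the theorem of Lawson and Michelsohn we may assume that $\partial W$ has $H>0$. After shrinking the immersion by a homothety, $H>1$. Theorem \ref{T:approx} now gives (2).
\end{proof}

\subsection*{Embedded hypersurfaces}

\begin{lemma}\label{L:embedded}
Let $\Sigma$ be given by Theorem \ref{T:glue} for Example \ref{X:tube} or Example \ref{X:torus}. For $p\in P$, lying over $x_p\in K_L$, let
\[
\mathsf R_p:=\{x_p+\lambda\vv_p:\lambda\ge1+\rho\}.
\]
If these rays are at mutual distance at least $2.2$ and $h$ is small, then $\Sigma$ is properly embedded.
\end{lemma}

\begin{proof}
By Theorem \ref{T:glue}(1) and Proposition \ref{P:block}(4), $\EE_p$ lies within distance $1+o(1)$ of $\mathsf R_p$. So the blocks are disjoint, and each is embedded. The map $X^\zeta_u$ is an embedding, since it is a small normal graph over the tube. It remains to show that $\EE_p\setminus\partial\EE_p$ contains no point of $X_u^\zeta(M)$ outside the cap at $p$.

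Suppose that there is such a point $\mathbf x$ for arbitrarily small $h$. It is at distance $\rho+o(1)$ from $K_L$, and within $1+o(1)$ of a point $x_p+\lambda\vv_p$ of $\mathsf R_p$. The distance from this last point to $K_L$ is at least $0.99\lambda$. In Example \ref{X:tube} this follows by considering the $\R^q$ component. In Example \ref{X:torus} it holds because symmetry forces $\vv_p$ to be radial, while $K_L$ lies in a sphere about the origin. Hence $\lambda$ is bounded. As $K_L$ converges locally to its tangent plane, the distance is then $\lambda+o(1)$. It follows that $\lambda=1+\rho+o(1)$ and $\mathbf x=X(p)+o(1)$.

The principal curvatures of the tube are at least $-C/L$, and $|u|\le Ch^2$. By Theorem \ref{T:glue}(1), in the coordinates at $p$ and in a fixed neighborhood of the origin, $X^\zeta_u(M)$ is a graph on which
\[
z\le Ch^2+Ch|x|+C|x|^2/L\le|x|^2/8+C'h^2 .
\]
Since $\mathbf x$ is not in the cap, it does not lie over $hD$. This contradicts Proposition \ref{P:block}(3) with $\Lambda'>C'$.
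\end{proof}

\begin{theorem}\label{T:emb}
For each $k\ge1$ there is $n_0(k)$ with the following property. Let $K$ be a closed connected $k$-manifold, embedded in $\R^{2k+1}$, and let $n\ge n_0(k)$. Then the unit normal bundle of $K$ in $\R^{n+1}$ underlies a properly embedded CMC hypersurface $\Sigma\subset\R^{n+1}$ with Delaunay ends. In particular $\pi_i(\Sigma)\cong\pi_i(K)$ for $i<n-k$.
\end{theorem}

\begin{proof}
We use Example \ref{X:tube}, with the choices of Lemma \ref{L:directions} and Proposition \ref{P:flex}. Let $\mathcal Z(\zeta,(\vv_p))$ be the point of $Z$ nearest to $(\zeta_p-\Pi_p\vv_p)_{p\in P}$, and apply Theorem \ref{T:glue}. We have
\[
\vv_p=\nu^\zeta(p)+O(h)=\theta_p+\zeta_p+O(h),
\]
so $\zeta_p-\Pi_p\vv_p=O(h)$. Since $\epsilon_h/h\to\infty$, the point $(\zeta_p-\Pi_p\vv_p)$ already lies in $Z$. The equation $\mathcal Z(\zeta,(\vv_p))=\zeta$ therefore gives $\Pi_p\vv_p=0$. This means that $\vv_p$ is a multiple of $\theta_p$ plus a vector tangent to $K_L$. Consequently the $\R^q$ component of $\vv_p$ is exactly a positive multiple of $e_p$. By \eqref{E:cluster} this component has length at least $0.99$, and the $\R^{2k+1}$ component has length at most $0.11$.

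We check the hypothesis of Lemma \ref{L:embedded}. Suppose that $p\ne p'$, and that points $x_p+\lambda\vv_p\in\mathsf R_p$ and $x_{p'}+\lambda'\vv_{p'}\in\mathsf R_{p'}$ are at distance less than $2.2$. Let $D:=|x_p-x_{p'}|$, and let $R$ be the smaller of the lengths of their $\R^q$ components. Then $R\ge0.99(1+\rho)>1.87$. Comparing $\R^q$ components gives
\begin{equation}\label{E:rays}
R\,|e_p-e_{p'}|<2.2\qquad\text{and}\qquad\lambda,\lambda'\le(R+2.2)/0.99 .
\end{equation}
If $D\le6$, then $|e_p-e_{p'}|\ge1.3$ by Lemma \ref{L:directions}, which contradicts \eqref{E:rays}. If $D>6$, we compare $\R^{2k+1}$ components and find
\[
D\le2.2+0.11(\lambda+\lambda')\le3+R/4 .
\]
Hence $R\ge2D$. Then $R\,|e_p-e_{p'}|\ge4$ by Lemma \ref{L:directions}, which again contradicts \eqref{E:rays}. So $\Sigma$ is properly embedded.

Finally, $\Sigma$ is an $\Ss^{n-k}$-bundle over $K$ with finitely many points removed, which gives the statement about homotopy groups.
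\end{proof}

\begin{corollary}
For every $n\ge n_0(4)$, each finitely presented group is the fundamental group of a properly embedded CMC hypersurface in $\R^{n+1}$ with finitely many Delaunay ends.
\end{corollary}

\begin{proof}
Each such group is the fundamental group of a closed four-manifold, and that manifold embeds in $\R^9$.
\end{proof}

\begin{theorem}\label{T:torus}
For every $n\ge3$, the manifold $T^2\times\Ss^{n-2}$ underlies a properly embedded CMC hypersurface in $\R^{n+1}$ with Delaunay ends.
\end{theorem}

\begin{proof}
Apply the symmetric case of Theorem \ref{T:glue} to Example \ref{X:torus}. Each $\vv_p$ is fixed by the stabilizer of $p$, so the rays $\mathsf R_p$ point radially away from the origin. They start on a common sphere about the origin, at mutual distances at least $\ell-o(1)>2.2$. Lemma \ref{L:embedded} therefore applies.
\end{proof}

\end{document}
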